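\documentclass[letterpaper,10pt]{article}
\usepackage[letterpaper,left=1in,right=1in,top=1.5in,bottom=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\UH}{\mathbb{H}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Wb}{{\overline{W}}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Kp}{\widehat{\mathrm{K}}}
\newcommand{\Kst}{\mathrm{K}^{\mathrm{st}}}
\newcommand{\Ktop}{\mathrm{K}^{\mathrm{top}}}
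\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Dqc}{\mathrm{D}_{\mathrm{qc}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
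\newtheorem{remark}[theorem]{Remark}

\title{Noncommutative Quillen--Lichtenbaum fails\\ for smooth and proper dg categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Using stability conditions in characteristic $p$, we give a negative answer to the noncommutative Quillen--Lichtenbaum question of Antieau and Heller. For every $n\geq2$ we construct a smooth and proper Calabi--Yau dg category over $\CC$ whose algebraic $K$-theory mod $n$ does not inject into its topological $K$-theory mod $n$ in any positive degree. The examples are quotients of derived categories of abelian varieties by Fourier--Mukai autoequivalences of prime order.

\paragraph{Mathematics Subject Classification 2020.}
Primary: 19E08, 19D55, 14A22. Secondary: 14F08, 14K22, 16E45.
\end{abstract}

\section{Introduction}

To a $\CC$-linear dg category $\cC$, Blanc~\cite{blanc} attaches semi-topological and topological $K$-theory spectra, together with comparison maps
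$$\K(\cC)\longrightarrow\Kst(\cC)\longrightarrow\Ktop(\cC)=\Kst(\cC)[\beta^{-1}],$$
where $\beta$ is the Bott class. The main theorem of Antieau and Heller~\cite[Theorem~3.3]{ah}, conjectured by Blanc, says that the first map is an equivalence modulo every $n\geq1$. They ask whether the comparison extends to $\Ktop$ in high degrees~\cite[Question~4.2]{ah}. That is, if $\cC$ is smooth and proper, is
\begin{equation}\label{eq:QL}
\pi_m(\K(\cC)/n)\longrightarrow\pi_m(\Ktop(\cC)/n)
\end{equation}
an isomorphism for $m\gg0$? For smooth varieties the answer is yes. This is the Quillen--Lichtenbaum conjecture, a consequence of the norm residue theorem.

Our dg categories are small, pretriangulated and idempotent complete, functors are derived, and group actions are homotopy coherent. Fix a prime $p$ and put $G=\ZZ/p$, $k=\overline{\FF}_p$ and $W=W(k)$. A ring as a subscript denotes base change. If $G$ acts on a dg category $\cE$, then $\cE^{hG}$ is the category of equivariant objects. It contains the crossed product $\cE_{hG}$ as the thick subcategory generated by the induced objects.

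We show that the answer to the question is no, for every $n\geq2$. More precisely, Theorem~\ref{thm:main} gives a smooth and proper Calabi--Yau category for which \eqref{eq:QL} fails to be injective for every $m\geq1$ and every $n$ divisible by $p$. There are three steps. First, we construct an action of $G$ on $\cC=\Perf(A)$, where $A$ is a power of an elliptic curve over $W$ with ordinary reduction. The action does not come from automorphisms of $A$. Second, we prove that $(\cC_k)_{hG}=(\cC_k)^{hG}$, as would be the case for a free action on a variety. It follows that the $p$-adic $K$-theory of the crossed product specializes from characteristic zero to characteristic $p$. Third, we show that the $p$-adic $K$-theory of $\cC$ nevertheless contains an invariant class which behaves like the class of a fixed point. It produces $\beta$-power torsion classes, which Hochschild homology in characteristic $p$ detects in $H_*(G;k)$.

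The closest earlier work is that of Wei~\cite{wei}, who proves the comparison for coherent sheaves on singular varieties. Wei also gives a smooth category and a proper category for which it fails~\cite[Proposition~6.8]{wei}, and lists the case of categories that are both smooth and proper as open. Our actions are an algebraic form of the asymmetric orbifolds of Narain, Sarmadi and Vafa~\cite{nsv}. We study them by Smith theory for Tate categories, in the spirit of Treumann~\cite{treumann}, and by means of Liu's stability conditions on products~\cite{liu}.

\section{Asymmetric actions on abelian varieties}\label{sec:actions}

Put $D=4p-1$, $\theta=i\sqrt D$, $\omega=(1+\theta)/2$ and $\oo=\ZZ[\omega]\subset\CC$. Then $\omega+\bar\omega=1$ and $\omega\bar\omega=p$, so no positive power of $\omega$ is real. The units of $\oo$ are $\pm1$. By Deuring's theorem there is an elliptic curve over $\FF_p$ whose Frobenius has trace $1$. It is ordinary. Let $E$ be its canonical lift over $W$. Then $\oo$ acts on $E$, with $\omega$ lifting Frobenius, and $E[p^\infty]\cong\mu_{p^\infty}\times\QQ_p/\ZZ_p$.

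We identify $E^N$ with its dual, so that the dual of $a\in M_N(\oo)$ is its conjugate transpose $a^\dagger$. A Hermitian matrix $h\in M_N(\oo)$ is the N\'eron--Severi class of a line bundle $L_h$, which is determined up to $\Pic^0$ and has $\chi(L_h)=\det h$. If $h=\alpha+\alpha^\dagger$, one can take the pullback of the Poincar\'e bundle along $(1,\alpha)$.

Call a $W$-linear autoequivalence of $\Perf(E^N)$ \emph{neutral} if it is a composite of a translation, a twist by $\Pic^0$ and a shift. On a product, neutral autoequivalences are exterior products of neutral ones. Let $\Gamma_N$ be the group generated by the neutral autoequivalences, the functors $a_*$ for $a\in\GL_N(\oo)$, the functors $L_h\otimes-$, and the Fourier--Mukai transforms $\cF_j$ in the first $j$ coordinates~\cite{mukai}. Translations and twists give an action of pairs $(x,\xi)\in E^N(k)\times E^N(k)$ on $\Perf(E_k^N)$. Conjugation by $\Phi\in\Gamma_N$ acts on these pairs by a matrix $\smat abcd\in\GL_{2N}(\oo)$ which is unitary for the form
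$$\langle(x,\xi),(y,\eta)\rangle=x^\dagger\eta-\xi^\dagger y;$$
see~\cite{orlov,polishchuk}. We choose signs so that $a_*$ has matrix $\smat a00{(a^\dagger)^{-1}}$, $L_h\otimes-$ has matrix $\smat10h1$, and $\cF_j$ acts by $(x,\xi)\mapsto(\xi,-x)$ in the first $j$ coordinates. We call $\Phi$ \emph{elementary} if $\Phi=\Phi_1\cF_j\Phi_2$, where $\Phi_1$ and $\Phi_2$ are composites of functors $a_*$ and $L_h\otimes-$.

We will use twice the following observation. If $T\in\Perf(E_k^N\times E_k)$ is invariant under all twists by $\Pic^0(E_k)$, then $T$ is supported over finitely many points of the last factor. Indeed, tensor $T$ with a generator of $\Perf(E_k^N)$ and push forward to $E_k$. The cohomology sheaves of the result are invariant under twists, and taking determinants shows that they have rank zero.

\begin{lemma}\label{lem:FM}
\begin{enumerate}
\item[{\rm(i)}] An element of $\Gamma_N$ whose matrix is the identity is neutral.
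\item[{\rm(ii)}] A unitary matrix with $b\in\GL_N(\oo)\smat{1_j}000\GL_N(\oo)$ is the matrix of an elementary autoequivalence.
\item[{\rm(iii)}] Let $\Phi$ be elementary and suppose that $\nu=a+bh$ has nonzero determinant. Then
$$\nu^*\Phi(L_h)\simeq C\otimes_WL_{\nu^\dagger(c+dh)},$$
where $C\in\Perf(W)$ has Euler characteristic $\pm\det\nu$, with a sign independent of $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the image of a skyscraper sheaf on the special fiber is invariant under $\Pic^0$, so it has finite support. It has the self-extensions of a skyscraper sheaf, so it is a shift of one. Hence, up to shift, the special fiber of the kernel is a line bundle on the graph of an automorphism~\cite[Corollaries~5.23 and~6.14]{huybrechts}. The kernel is then a $W$-flat sheaf whose direct image on either factor is a line bundle, so it has the same form. Since the matrix is the identity, the automorphism is a translation and the line bundle lies in $\Pic^0$.

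In (ii) we may assume that $b=\smat{1_j}000$. Since $ab^\dagger$ is Hermitian, $a_{11}$ is Hermitian and $a_{21}=0$. Multiplying on the right by some $\smat10h1$ makes $a_{11}=0$. Multiplying on the right by the matrix of $\cF_j^{-1}$ then makes $b=0$. A unitary matrix with $b=0$ is the matrix of $L_{ca^{-1}}\otimes a_*(-)$.

Statement (iii) is stable under composing on either side with $a_*$ or with a line bundle, so we may take $\Phi=\cF_j$. Then $\nu(x_1,x_2)=(h_{11}x_1+h_{12}x_2,x_2)$. Write $h[x]=x^\dagger hx$. By base change, $\nu^*\Phi(L_h)$ is the direct image, along the variable $w\in E^j$, of a line bundle with Hermitian form
$$h[(w,x_2)]-2\re w^\dagger(h_{11}x_1+h_{12}x_2)=h_{11}[w-x_1]-h_{11}[x_1]+h_{22}[x_2].$$
This gives the formula with $C=\mathrm{R}\Gamma(L_{h_{11}})$.
\end{proof}

For $F\in\Perf(E_k^N)$ put $P_F(h)=\chi(L_h,F)=\int e^{-h}\ch(F)$. The complexification of the lattice of Hermitian matrices over $\oo$ is $M_N(\CC)$. So $P_F$ extends to a complex polynomial on $M_N(\CC)$, and $P_F(h^\dagger)=\overline{P_F(h)}$.

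\begin{lemma}\label{lem:poly}
\begin{enumerate}
\item[{\rm(i)}] For $\Phi\in\Gamma_N$ and $h\in M_N(\CC)$ with $a+bh$ invertible,
$$P_F(h)=\pm\det(a+bh)\,P_{\Phi F}\big((c+dh)(a+bh)^{-1}\big),$$
with a sign depending only on $\Phi$.
\item[{\rm(ii)}] If $F\in\Perf(E_k^N)$ and $F'\in\Perf(E_k^{N'})$, then $P_{F\boxtimes F'}\smat{h_{11}}0{h_{21}}{h_{22}}=P_F(h_{11})P_{F'}(h_{22})$.
\end{enumerate}
\end{lemma}

\begin{proof}
As an identity of rational functions, (i) is compatible with composition. For the generators and for Hermitian $h$ over $\oo$, it follows from Lemma~\ref{lem:FM}(iii) and $\chi(\Phi L_h,\Phi F)=\chi(L_h,F)$. Such $h$ are Zariski dense.

For (ii), let $F'$ be defined over $\FF_q$, where $q=p^e$, and put $P_j(h)=\int e^{-h}\big(\ch(F)\boxtimes\ch_j(F')\big)$. Pullback by the Frobenius $\omega^e$ multiplies $\ch_j(F')$ by $q^j$. With $\nu=\smat100{\omega^e}$ we obtain $q^jP_j(\nu^\dagger h\nu)=q^{N'}P_j(h)$. If a monomial of $P_j$ has degree $r$ in $h_{12}$ and degree $r'$ in $h_{21}$, then $\omega^{er}\bar\omega^{er'}$ must therefore be real, so $r=r'$. Thus $P_{F\boxtimes F'}$ is independent of $h_{21}$ when $h_{12}=0$, and we conclude by the K\"unneth formula.
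\end{proof}

Now consider pairs $\Omega\in M_g(\oo)$, $\zeta\in\GL_g(\ZZ)$, with $g>0$, such that
\begin{equation}\label{eq:datum}
\begin{gathered}
f=\Omega-\Omega^\dagger\in\GL_g(\oo),\qquad f/\theta\ \text{is positive definite},\\
\zeta^\dagger\Omega\zeta=\Omega,\qquad 1+\zeta+\dots+\zeta^{p-1}=0.
\end{gathered}
\end{equation}
Put $A=E^g$. Since $f$ is invertible, there is an orthogonal decomposition $\oo^{2g}=V\oplus V'$, where $V$ is the graph of $\Omega$ and $V'$ is the graph of $\Omega^\dagger$. The matrix of $\zeta_*$ acts as $\zeta$ on both summands. For a power of $A$, we write $V_j$ and $V_j'$ for the summands belonging to the $j$th factor.

On $A\times A$, the unitary matrix which exchanges $V_1$ with $V_2$ and is the identity on $V_1'\oplus V_2'$ has $b=\smat{-f^{-1}}{f^{-1}}{f^{-1}}{-f^{-1}}$. By Lemma~\ref{lem:FM}(ii) it is the matrix of an elementary autoequivalence. We call any such autoequivalence a \emph{half swap}. Let $\cB$ denote $\Perf(A)$ with $G$ acting through the automorphism $\zeta$ of $A$, and let $\cB_0$ denote $\Perf(A)$ with the trivial action.

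\begin{definition}
Let $\cC$ be $\Perf(A)$ with a $W$-linear action of $G$. The action is \emph{asymmetric} if the following hold for some pair as in~\eqref{eq:datum}.
\begin{enumerate}
\item[(a)] The generator of $G$ acts by an element of $\Gamma_g$ whose matrix is $\zeta$ on $V$ and the identity on $V'$.
\item[(b)] There is a second $W$-linear action $\cC'$ on $\Perf(A)$ and an equivariant equivalence $s:\cB\otimes\cB_0\to\cC'\otimes\cC$ whose underlying functor is a half swap.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:asym}
A tensor product of asymmetric actions is asymmetric. So is the twist of an asymmetric action by a class in $H^2(G;W^\times)$, since we can twist $\cC'$ by the inverse class.

The equivariant object $s(\cO_0)$, where $\cO_0$ is the structure sheaf of the zero section, is a line bundle on the image of $b$. This image is the antidiagonal, so $s(\cO_0)$ is the kernel of an equivalence. We obtain equivariant equivalences $\cC'\simeq\cC^{\mathrm{op}}$ and $\cC'\otimes\cC\simeq\Fun_W(\cC,\cC)$, the second of which takes $s(\cO_0)$ to the identity functor.
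\end{remark}

\begin{proposition}\label{prop:exist}
Asymmetric actions exist for every $p$.
\end{proposition}

\begin{proof}
We first find a pair as in~\eqref{eq:datum}. As $D-1\equiv2\pmod 4$, it is a sum of three squares. Multiplication by a pure quaternion gives a skew-symmetric $J\in M_4(\ZZ)$ with $J^2=1-D$. Let $\Omega_0$ be the sum of the scalar matrix $\omega$ and the upper triangular part of $J$. Then $\Omega_0-\Omega_0^\dagger=\theta+J$ has inverse $J-\theta$, and $1+J/\theta$ has eigenvalues $1\pm\sqrt{1-1/D}>0$. Next, the discriminant bilinear form of the root lattice $\mathrm{A}_{p-1}^{\oplus4}$ is a multiple of the standard form on $\FF_p^4$, which has a totally isotropic plane. This plane defines a positive definite unimodular overlattice. The cyclic permutation of the $p$ coordinates of $\mathrm{A}_{p-1}$ acts trivially on the discriminant group, so it induces an automorphism $\zeta_0$ of the overlattice. Let $\Omega_1$ be the Kronecker product of $\Omega_0$ with the Gram matrix of the overlattice, and let $\zeta_1=1\otimes\zeta_0$. This pair satisfies~\eqref{eq:datum}.

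Let $s_1$ be a half swap for $(\Omega_1,\zeta_1)$. Put $(\Omega,\zeta)=(\Omega_1\oplus\Omega_1,\zeta_1\oplus\zeta_1^{-1})$ and let $s$ be a half swap for this new pair. The matrix of
$$\rho_0=(\zeta_1\times1)_*\,s_1\,(\zeta_1\times1)_*^{-1}\,s_1^{-1}\in\Gamma_g$$
is $\zeta$ on $V$ and the identity on $V'$. Hence $\Theta=s(\zeta\times1)_*s^{-1}$ has the same matrix as $\zeta_*\rho_0^{-1}\boxtimes\rho_0$. By Lemma~\ref{lem:FM}(i), $\Theta\simeq\rho'\boxtimes\rho$, where $\rho',\rho\in\Gamma_g$ have the matrices of $\zeta_*\rho_0^{-1}$ and $\rho_0$. The functors $\rho'^p$ and $\rho^p$ are neutral, and their exterior product is the identity. So $\rho^p\simeq[e]$ and $\rho'^p\simeq[-e]$ for some $e$. Replace $(\Omega,\zeta)$ by the sum of $p$ copies of it, and $s,\rho,\rho'$ by $s^{\boxtimes p},\rho^{\boxtimes p}[-e],\rho'^{\boxtimes p}[e]$. Now $\rho$ and $\rho'$ have order $p$.

The space $\Aut_W(\Perf(A))$ has $\pi_1=W^\times$ and no higher homotopy groups. So the obstructions to extending $\rho$ and $\rho'$ to coherent actions lie in $H^3(G;W^\times)$. They add under exterior products, and therefore vanish after we pass to $p$ copies once more. We obtain actions $\cC$ and $\cC'$. The action $\cC'\otimes\cC$ and the transport of $\cB\otimes\cB_0$ along $s$ both extend $\Theta$, so they differ by a class in $H^2(G;W^\times)$. We absorb this class into $\cC'$.
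\end{proof}

\section{Stability conditions on powers of an elliptic curve}\label{sec:stability}

Until Lemma~\ref{lem:devissage} we work over $k$ and write $E$ for $E_k$. A stability condition is a central charge $Z$ with a compatible slicing $\cP$, as in~\cite{bridgeland}. We mention the support property where it is used. It is automatic, with respect to the image of $Z$, when that image is discrete. A stability condition on $\Perf(E^N)$ is \emph{invariant} if it is preserved by translations and by twists by $\Pic^0$. The group $\Gamma_N$ permutes the invariant stability conditions.

Call $\Omega\in M_N(\oo)$ \emph{positive} if $(\Omega-\Omega^\dagger)/\theta$ is positive definite and its determinant is a $p$-adic unit. Put $Z_\Omega(F)=P_F(\Omega)$. This takes values in a lattice in $\QQ(\omega)$.

\begin{proposition}\label{prop:stab}
Let $\Omega$ and $\Omega'$ be positive.
\begin{enumerate}
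\item[{\rm(i)}] There is an invariant stability condition $\sigma_\Omega$ with central charge $Z_\Omega$ for which skyscraper sheaves are semistable of phase $0$. Every invariant stability condition with central charge $\pm Z_\Omega$ is a shift of $\sigma_\Omega$.
\item[{\rm(ii)}] If $S$ is $\sigma_\Omega$-semistable of phase $\phi$ and $S'$ is $\sigma_{\Omega'}$-semistable of phase $\phi'$, then $S\boxtimes S'$ is $\sigma_{\Omega\oplus\Omega'}$-semistable of phase $\phi+\phi'$.
\end{enumerate}
\end{proposition}

Existence rests on Liu's theorem~\cite{liu}. Uniqueness is due to Li, Macr\`i, Perry, Stellari and Zhao~\cite[Theorem~1.1]{lmpsz}, building on~\cite{flz}. We give a version of their argument because we need its intermediate step. The proof of (ii) uses an induction on discriminants of the kind found in~\cite{bms}.

Let $X=E^N$ and let $i_e:X\to X\times E$ be the fiber over $e\in E(k)$. For $F,F'\in\Perf(X\times E)$,
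\begin{equation}\label{eq:fibers}
\Hom^j(i_e^*F,i_e^*F')=0\ \text{ for all $e$ and all $j\leq0$}\quad\Longrightarrow\quad\Hom(F,F')=0.
\end{equation}
Indeed, the direct image of $F^\vee\otimes F'$ on $E$ then has all its fibers, and hence all its cohomology sheaves, in positive degrees.

\begin{lemma}\label{lem:unique}
\begin{enumerate}
\item[{\rm(i)}] If $(Z,\cP)$ is invariant on $X\times E$, then $Z\circ i_{e*}$ and the categories $\{S:i_{e*}S\in\cP(\phi)\}$ form an invariant stability condition on $X$, independent of $e$.
\item[{\rm(ii)}] Two invariant stability conditions on $E^N$ with the same central charge differ by an even shift.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), since $i_{e*}$ is faithful, we only need Harder--Narasimhan (HN) filtrations. An HN factor $T$ of $i_{e*}S$ is invariant under $\Pic^0(E)$, so it is supported on finitely many fibers. The HN filtration splits according to these fibers, so $T$ is supported over $e$. A local parameter at $e$ acts as zero on $i_{e*}S$, and hence on $T$ by functoriality of HN factors. Therefore $i_{e*}i_e^*T\simeq T\oplus T[1]$. The functor $i_{e*}\pr_{X*}$ fixes the left side, so $i_{e*}\pr_{X*}T\simeq T$ by the Krull--Schmidt theorem. Thus $\pr_{X*}$ carries the HN filtration of $i_{e*}S$ to one of $S$.

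We prove (ii) by induction, the case of a point being clear. Let $\cP$ and $\cP'$ be the two slicings on $X\times E$. After an even shift they induce the same slicing on $X$. The left and right adjoints of $i_{e*}$ are $i_e^*$ and $i_e^*[-1]$. So if $F$ has phase $\phi$ for either slicing, then the phases of $i_e^*F$ lie in $[\phi,\phi+1]$. By~\eqref{eq:fibers}, $\cP(\phi)\subset\cP'([\phi-1,\phi+1])$, and symmetrically.

Let $F\in\cP(\phi)$ and let $T\to F$ be its first HN factor for $\cP'$, with phase $\psi$ and cone $F''$. Suppose that $\psi>\phi$. We have $F''[-1]\in\cP'(<\psi-1)\subset\cP(<\psi)$, so $T\in\cP([\psi-1,\psi))$. This is impossible, as $Z(T)$ has phase $\psi$. Hence $\cP(\leq\phi)\subset\cP'(\leq\phi)$ for all $\phi$, and by symmetry the slicings agree.
\end{proof}

Let $\sigma=(Z,\cP)$ be an invariant stability condition on $X$ whose central charge is numerical and takes values in $\oo$. For $F\in\Perf(X\times E)$ and a vector bundle $U$ on $E$, put
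$$\br(F)=Z(i_e^*F),\qquad\bd(F)=Z(\pr_{X*}F),\qquad Q=-\im(\bd\,\bar\br),\qquad F_U=\pr_{X*}(F\otimes U^\vee).$$
For $z$ in the upper half plane $\UH$ we have
\begin{equation}\label{eq:Q}
4\im(z)\,Q=|\bd-z\br|^2-|\bd-\bar z\br|^2.
\end{equation}
In particular, $Q$ is negative definite on the kernel of $\bd-z\br$ in $\oo^2\otimes\RR$.

\begin{lemma}\label{lem:family}
There is a continuous family of invariant stability conditions $\sigma_z=(\bd-z\br,\cP_z)$ on $X\times E$, indexed by $z\in\UH$, with the following properties.
\begin{enumerate}
\item[{\rm(a)}] $i_{e*}\cP(\phi)\subset\cP_z(\phi)$.
\item[{\rm(b)}] Let $U$ be a stable bundle of slope $\mu$ and let $\psi=\frac1\pi\arg(\mu-z)\in(-1,0)$. If $F\in\cP_z(\phi)$, then $F_U\in\cP([\phi-\psi-1,\phi-\psi])$.
\item[{\rm(c)}] $Q(F)\geq0$ for every $\sigma_z$-semistable $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that any invariant stability condition with central charge $\bd-z\br$ has these properties after an even shift. Lemma~\ref{lem:unique} gives (a). Some autoequivalence of $\Perf(E)$ takes the skyscraper sheaves to the stable bundles of slope $\mu$. Transporting by it and applying Lemma~\ref{lem:unique} again, we find $\psi'\equiv\psi\pmod2$ such that $\cP(\phi)\boxtimes U\subset\cP_z(\phi+\psi')$ for all $\phi$. There are nonzero maps $U\to\cO_e$ and $\cO_e\to U[1]$, so $\psi'\in[-1,0]$ and $\psi'=\psi$. The right and left adjoints of $-\boxtimes U$ are $F\mapsto F_U$ and $F\mapsto F_U[1]$, which gives (b).

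For (c), put $\alpha=\bd(F)-z\br(F)$ and $\alpha'=\bd(F)-\bar z\br(F)$. By (b), the number
$$\frac{Z(F_U)}{\rk U}\cdot\frac{\mu-z}{\alpha}=\frac{|\mu-z|^2}{z-\bar z}\left(1-\frac{\mu-z}{\mu-\bar z}\cdot\frac{\alpha'}{\alpha}\right)$$
has nonpositive imaginary part. The numbers $(\mu-z)/(\mu-\bar z)$ for $\mu\in\QQ$ are dense in the unit circle. Hence $|\alpha'|\leq|\alpha|$, and (c) follows from~\eqref{eq:Q}.

Now we prove existence. Liu shows~\cite[Theorem~1.1 and Section~4]{liu}, over any algebraically closed field, that a stability condition on $X$ with central charge in $\QQ+i\QQ$ and positive rational numbers $t_1,t_2$ give a stability condition on $X\times E$ with central charge
$$\re\bd+t_1\im\br+i(\im\bd-t_2\re\br).$$
Its heart is a tilt of the Abramovich--Polishchuk heart, at a slope defined in terms of $\br$ and $\bd$. The Abramovich--Polishchuk heart is local over $E$ and independent of a polarization, so the result is invariant if the input is. Divide $\im Z$ by $\sqrt D$, apply the theorem with $(t_1,t_2)=(D,1)$, and multiply the imaginary part of the result by $\sqrt D$. After an even shift this gives $\sigma_z$ for $z=\theta$.

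By (c), $\sigma_\theta$ has the support property for $Q$ on the lattice $\oo^2$. By~\cite[Theorem~1.2]{bayer}, a neighborhood of $\sigma_\theta$ is a covering space of the component containing $\bd-\theta\br$ of the set of central charges whose kernel is $Q$-negative definite. Since $\UH$ is simply connected, we obtain the family $\sigma_z$. Its members are invariant by uniqueness of path lifting, and no further shift is needed in (a) by continuity.
\end{proof}

Let $\sigma'$ be a second such stability condition, on $X'=E^{N'}$, and let $t\in\RR$. Say that a Fourier--Mukai functor $\Phi:\Perf(X)\to\Perf(X')$ is \emph{$t$-monotone} if $\Hom(\Phi S,S')=0$ whenever $S$ and $S'$ are semistable of phases $\phi$ and $\phi'$ with $\phi+t>\phi'$.

\begin{lemma}\label{lem:monotone}
If $\Phi$ is $t$-monotone for $\sigma$ and $\sigma'$, then $\Phi_E=\Phi\boxtimes\id_E$ is $t$-monotone for $\sigma_z$ and $\sigma'_z$, for every $z\in\UH$.
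\end{lemma}

\begin{proof}
Suppose not. The values of $Q$ on semistable objects lie in $\frac12\sqrt D\,\ZZ_{\geq0}$, so we can choose a counterexample $(F,F',z_0)$ with $Q(F)+Q(F')$ minimal. By~\eqref{eq:Q}, the central charges of $F$ and $F'$ do not vanish for any $z\in\UH$. So their phases extend to bounded harmonic functions $\phi(z)$ and $\phi'(z)$, which are continuous up to the real line except at two points at most. Put $\delta=\phi+t-\phi'$, and let $\Delta\subset\UH$ be the component of $\{\delta>0\}$ containing $z_0$.

We claim that $F$ and $F'$ are semistable of phases $\phi(z)$ and $\phi'(z)$ throughout $\Delta$. This is a closed condition. Suppose that it holds at $z\in\Delta$, and let $F_j$ be the Jordan--H\"older factors of $F$ there. By~\eqref{eq:Q}, Lemma~\ref{lem:family}(c) and the triangle inequality, $Q(F)\geq\sum Q(F_j)$, strictly unless the vectors $(\br(F_j),\bd(F_j))$ are all proportional. Some $F_j$ has $\Hom(\Phi_EF_j,F')\neq0$, so by minimality they are proportional. Stability is an open condition, so $F$ remains semistable near $z$. The same argument applies to $F'$, and the claim follows.

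The maximum principle for bounded harmonic functions allows finitely many exceptional boundary points. So the boundary of $\Delta$ contains a real point near which $\phi$ and $\phi'$ are continuous and $\delta$ is positive. Hence $\Delta$ contains a half disc centered at a rational number $\mu$ with the same properties. Let $U$ be stable of slope $\mu$. Let $z$ tend to $\mu$ along a ray, on which $\psi$ takes any prescribed value in $(-1,0)$. Lemma~\ref{lem:family}(b) gives $F_U\in\cP([\phi(\mu)-\psi-1,\phi(\mu)-\psi])$ for all these $\psi$, so $F_U\in\cP(\phi(\mu))$. Likewise $F'_U\in\cP'(\phi'(\mu))$. As $\delta(\mu)>0$, we get $\Hom^j(\Phi(F_U),F'_U)=0$ for all $j\leq0$ and all such $U$. After an autoequivalence of $\Perf(E)$, the functors $(-)_U$ become the functors $i_e^*$. So \eqref{eq:fibers} gives $\Hom(\Phi_EF,F')=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
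Uniqueness is Lemma~\ref{lem:unique}(ii). Suppose first that $\Omega$ and $\Omega'$ are diagonal, with entries in $\oo\cap\UH$. Then (i) follows from Lemma~\ref{lem:family} by induction on $N$. For (ii), the functor $\Perf(k)\to\Perf(E^N)$ sending $k$ to $S$ is $\phi$-monotone, and its left adjoint is $(-\phi)$-monotone. By repeated use of Lemma~\ref{lem:monotone}, the same holds for $S\boxtimes-:\Perf(E^{N'})\to\Perf(E^{N+N'})$ and its left adjoint. So the phases of $S\boxtimes S'$ are both at least and at most $\phi+\phi'$.

In general, put $H=(\Omega-\Omega^\dagger)/\theta$. Then $\Omega-\omega H$ is Hermitian. The Hermitian form $H$ is unimodular over $\oo\otimes\ZZ_{(p)}$, which is \'etale over $\ZZ_{(p)}$, so it has an orthogonal basis. Clearing denominators gives an isogeny $\nu\in M_N(\oo)$ of degree prime to $p$ such that $\nu^\dagger\Omega\nu=h+\Omega_0$, with $h$ Hermitian over $\oo$ and $\Omega_0$ diagonal as above. We have $\deg(\nu)Z_\Omega(F)=Z_{\Omega_0}(\nu^*F\otimes L_h^{-1})$. Declare $F$ semistable of phase $\phi$ if $\nu^*F\otimes L_h^{-1}$ is so for $\sigma_{\Omega_0}$. The functor $\nu^*$ is faithful, and $\nu^*\nu_*$ is a sum of translations. So $\nu_*\nu^*F$ has an HN filtration, and so does its summand $F$. This defines $\sigma_\Omega$. The construction is compatible with direct sums, so (ii) follows from the diagonal case.
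\end{proof}

Finally, let $R$ be the ring of integers in a finite extension of $W[1/p]$, with uniformizer $\varpi$. Let $X=E_R^N$, let $i:X_k\to X$ be the special fiber, and let $\Perf_0(X)$ consist of the perfect complexes supported on $X_k$. The heart $\cA=\cP((0,1])$ of $\sigma_\Omega$ is noetherian, because $\re Z_\Omega$ and $\im Z_\Omega$ have discrete images~\cite[Proposition~5.0.1]{ap}.

\begin{lemma}\label{lem:devissage}
There is a stability condition on $\Perf_0(X)$ whose semistable objects of phase $\phi$ are the iterated extensions of objects of $i_*\cP(\phi)$. Its heart $\cA_R$ is noetherian, and $i_*$ identifies $\cA$ with the full subcategory of objects of $\cA_R$ killed by $\varpi$.
\end{lemma}

\begin{proof}
The triangle $S[1]\to i^*i_*S\to S$ shows that $\Hom^j(i_*S,i_*S')=\Hom^j(S,S')$ for $S,S'\in\cA$ and $j\leq0$. By~\cite[1.3.13--1.3.14]{bbd}, the extension closure $\cA_R$ of $i_*\cA$ is the heart of a bounded $t$-structure on the triangulated category it generates, which is $\Perf_0(X)$. If $\varpi$ kills $T\in\cA_R$, then $i_*i^*T\simeq T\oplus T[1]$, so $T\simeq i_*H^0_\cA(i^*T)$. Hence $i_*\cA$ is closed under subobjects, and $\cA_R$ is noetherian. Since $\K_0(\Perf_0(X))=\K_0(X_k)$, the charge $Z_\Omega$ is a stability function on $\cA_R$. Its imaginary part is discrete and $\cA_R$ is noetherian, so HN filtrations exist by~\cite[Proposition~2.4]{bridgeland}. An object of $\cA$ is semistable if and only if its image is. Any semistable object is filtered by the kernels of the powers of $\varpi$, and the factors are semistable of the same phase.
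\end{proof}

\section{Vanishing of the Tate category}\label{sec:tate}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:tate}
Let $\cC$ be an asymmetric action. Let $R$ be $k$ or the ring of integers in a finite extension of $W[1/p]$. Then $(\cC_R)_{hG}=(\cC_R)^{hG}$.
\end{theorem}

Here is the idea. One may picture $\Perf(A)$ as the tensor product of two halves, attached to $V$ and $V'$, with $G$ acting on the first half with isolated fixed points. An equivariant object that is not built from induced ones would give a periodic object of the second half. We show that this half has no objects. The halves themselves are never defined; the proof uses only the half swap.

Let $u$ generate $H^2(G;\ZZ)$, and write $K^{tG}=K^{hG}[u^{-1}]$ for a complex $K$ with $G$-action. For $F\in\cE^{hG}$, the cone of $u:F\to F[2]$ lies in $\cE_{hG}$, and $u$ vanishes on induced objects. So the mapping complexes of the \emph{Tate category} $\cE^{hG}/\cE_{hG}$ are $\RHom(F,F')^{tG}$. In particular, $F\in\cE_{hG}$ if and only if $\REnd(F)^{tG}=0$. We work first over $W$, because the homotopy of $\Lambda=W^{tG}$ is the graded field $k[u^{\pm1}]$.

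\begin{lemma}\label{lem:trivial}
Let $G$ act trivially on $X=E^N$. Then $\Perf(X)^{hG}$ is generated as a thick subcategory by induced objects and objects with trivial action. Consequently, for $K,K'\in\Perf(X)^{hG}$,
$$K^{tG}\boxtimes_\Lambda K'^{tG}\simeq(K\boxtimes K')^{tG}\quad\text{in }\Dqc(X\times X).$$
\end{lemma}

\begin{proof}
In the Tate category $p=0$, so $K$ is a summand of $K/p$ there. The cohomology sheaves of $K/p$ are $p$-power torsion, so they have finite filtrations with trivial action on the factors. This proves the first claim. If $K$ is induced, then both sides of the formula vanish. If the action on $K$ is trivial, then $K^{tG}=K\otimes_W\Lambda$. So the natural map is an equivalence on generators.
\end{proof}

Now let $G$ act on $X=E^N$ through $\zeta\in\GL_N(\ZZ)$, where $1+\zeta+\dots+\zeta^{p-1}=0$. The fixed points are $p$-torsion. So every fixed $k$-point lifts to a unique fixed section $x$ of the constant subgroup $(\ZZ/p)^N\subset X$. Let $Y_X=\bigoplus_x\cO_x\in\Perf(X)^{hG}$ be the sum over these sections.

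\begin{lemma}\label{lem:isolated}
In the Tate category of $\Perf(X)$, every object is a retract of a finite sum of shifts of $Y_X$.
\end{lemma}

\begin{proof}
We have $\Perf(X)^{hG}=\mathrm{D}^b_{\mathrm{coh}}([X/G])$. Let $X^\circ$ be the complement of the fixed points of the special fiber. It is the union of the generic fiber and the locus where $G$ acts freely. So $H^*([X^\circ/G],\cO)$ is bounded, and some $u^m$ vanishes there. For any $Y$, the map $u^m:Y\to Y[2m]$ therefore factors through an object supported on the fixed $k$-points. Such an object is built from the residue fields $\cO_x/p$. As $u$ is invertible in the Tate category, $Y_X$ generates that category as a thick subcategory.

The objects $\cO_x$ are mutually orthogonal translates of $\cO_0$. Since $E$ is ordinary, the completion of $X$ along the zero section is equivariantly isomorphic to that of $\mathbb{G}_m^N$. So the equivariant Ext algebra of $\cO_0$ is
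$$H^*(\ZZ^N\rtimes G;W)=H_G^*(\RR^N/\ZZ^N;W),$$
where $\ZZ^N$ is the character lattice. The group $G$ has finitely many fixed points on $\RR^N/\ZZ^N$. By Borel's localization theorem, inverting $u$ gives a finite product of copies of $k[u^{\pm1}]$. Thus the graded endomorphism ring of $Y_X$ in the Tate category is semisimple. It follows that the retracts of finite sums of shifts of $Y_X$ form a thick subcategory.
\end{proof}

Next we extend HN filtrations to periodic complexes. Let $\Omega$ be positive and $X=E^N$. The category $\mathrm{Ind}(\Perf_0(X))\subset\Dqc(X)$ consists of the complexes that vanish after inverting $p$. The truncations $\tau_{\geq\phi}$ and $\tau_{>\phi}$ from Lemma~\ref{lem:devissage} extend to it by filtered colimits. Let $\gr^\phi$ be the cofiber of $\tau_{>\phi}\to\tau_{\geq\phi}$. On $X\times X$ we use $\sigma_{\Omega\oplus\Omega}$.

\begin{lemma}\label{lem:periodic}
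Let $G$ act trivially on $X$, let $K\in\Perf(X)^{hG}$, and put $M=K^{tG}$.
\begin{enumerate}
\item[{\rm(i)}] We have $\gr^\phi M\simeq i_*S_\phi$ with $S_\phi\in\cP(\phi)$. The set $\Sigma=\{\phi:S_\phi\neq0\}$ is a finite union of cosets of $2\ZZ$, and it is nonempty if $M\neq0$.
\item[{\rm(ii)}] We have $\gr^\phi(M\boxtimes_\Lambda M)\simeq\bigoplus_{\psi\in[0,2)}i_*(S_\psi\boxtimes S_{\phi-\psi})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cohomology objects of $M$, which a priori lie in $\mathrm{Ind}(\cA_W)$, lie in $\cA_W$. Indeed, this condition is thick in $K$. It holds for induced $K$, where $M=0$, and for trivial actions, where $M\simeq\bigoplus_{j\in\ZZ}(K/p)[2j]$. So it holds always, by Lemma~\ref{lem:trivial}. Since $M\simeq M[2]$ and $p$ acts as zero on $M$, Lemma~\ref{lem:devissage} gives all of (i) except the last claim. If $\Sigma$ is empty, then $M=\tau_{\geq\phi}M$ for every $\phi$. For $L\in\Perf(X)$, Serre duality gives $\Hom(L,i_*S)=\Hom(S,i^*L[N])^\vee$, which vanishes for all semistable $S$ of sufficiently large phase. Hence $\Hom(L,M)=0$ for all $L$, and $M=0$.

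For (ii) we use $\RR$-indexed decreasing filtrations with Day convolution. The Whitehead tower $\tau\Lambda$ is a filtered commutative $W$-algebra with jumps in $2\ZZ$. Tensoring with a $j$-connective $W$-module takes objects with phases $\geq\phi$ to objects with phases $\geq\phi+j$. So $\tau M=(\tau_{\geq\phi}M)_\phi$ is a module over $\tau\Lambda$, with jumps in $\Sigma$. Consider the filtered object
$$T=\tau M\boxtimes_{\tau\Lambda}\tau M.$$
Its colimit is $M\boxtimes_\Lambda M$. The object $i_*S\boxtimes_Wi_*S'$ is an extension of $i_*(S\boxtimes S')$ by $i_*(S\boxtimes S')[1]$. So by Proposition~\ref{prop:stab}(ii) and the bar construction, $T_\phi$ has phases $\geq\phi$. The bar construction also shows that $T$ is left Kan extended from $\Sigma+\Sigma$, which is a finite union of cosets of $2\ZZ$.

The associated graded of $\tau\Lambda$ is $k[2j]$ in weight $2j$ and zero in other weights. Because $u$ acts invertibly on $M$, the module $\gr(\tau M)$ is $\gr(\tau\Lambda)\otimes_k\bigoplus_{\psi\in[0,2)}\gr^\psi M$. Here the $k$-module $\gr^\psi M$ is an object of $\Dqc(X_k)$ with direct image $i_*S_\psi$, and so it is $S_\psi$ by Lemma~\ref{lem:devissage}. Passing to the associated graded is monoidal and preserves colimits. Hence $\gr^\phi T$ is the right side of (ii), which is semistable of phase $\phi$ by Proposition~\ref{prop:stab}(ii). It follows that the cofiber of $T_\phi\to M\boxtimes_\Lambda M$ is a filtered colimit of objects with phases $<\phi$. Therefore $T_\phi=\tau_{\geq\phi}(M\boxtimes_\Lambda M)$, which proves (ii).
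\end{proof}

\begin{proposition}\label{prop:overW}
If $\cC$ is an asymmetric action, then $\cC_{hG}=\cC^{hG}$.
\end{proposition}

\begin{proof}
Suppose that $F\in\cC^{hG}$ has $\REnd(F)^{tG}\neq0$. Let $F'\in\cC'^{hG}$ correspond to $F$ under $\cC'\simeq\cC^{\mathrm{op}}$, and put
$$\cN=s^{-1}(F'\boxtimes F)\in(\cB\otimes\cB_0)^{hG},\qquad M=\RHom_{\cB}(Y_A,\cN)^{tG}\in\Dqc(A).$$
Here $\RHom_\cB$ is taken along the first factor, so it has values in $\cB_0^{hG}$.

We claim that $M\neq0$. By Lemma~\ref{lem:trivial}, $\REnd(\cN)^{tG}$ is a tensor product of two nonzero $\Lambda$-modules, so it is nonzero. If $M=0$, then Lemma~\ref{lem:isolated} gives $\RHom(Y\boxtimes L,\cN)^{tG}=0$ for all $Y\in\cB^{hG}$ and $L\in\Perf(A)$. But the diagonal of $A$ is built from exterior products, so $\cN$ lies in the thick subcategory generated by the objects $Y\boxtimes L$. This proves the claim.

Exchanging the two factors $\cC$ is an equivariant autoequivalence of $(\cC'\otimes\cC)^{\otimes2}$ which fixes the equivariant object $(F'\boxtimes F)^{\boxtimes2}$. Conjugating by $s\boxtimes s$ gives an equivariant autoequivalence $\Xi$ of $(\cB\otimes\cB_0)^{\otimes2}$ which fixes $\cN\boxtimes\cN$. On $A^4$, the matrix of $\Xi$ exchanges $V_1$ with $V_3$ and $V_2'$ with $V_4'$, and is the identity on the other four summands. Reorder the factors as $\cB^{\otimes2}\otimes\cB_0^{\otimes2}$. By Lemma~\ref{lem:FM}(i), the underlying functor of $\Xi$ is $\Xi_1\boxtimes\Xi_2$ with $\Xi_1,\Xi_2\in\Gamma_{2g}$. The matrix of $\Xi_2$ exchanges the two copies of $V'$ and is the identity on the two copies of $V$.

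The map $\Aut(\cB^{\otimes2})\to\Aut(\cB^{\otimes2}\otimes\cB_0^{\otimes2})$ is equivariant. It is an inclusion of components, being injective on $\pi_0$ and the identity on $\pi_1=W^\times$. So the homotopy fixed point $\Xi\circ(\id\boxtimes\Xi_2^{-1})$ lifts. In other words, $\Xi_1$ has an equivariant structure for which $\Xi\simeq\Xi_1\boxtimes\Xi_2$ equivariantly.

For $Y\in(\cB^{\otimes2})^{hG}$ put $\mathbf M(Y)=\RHom_{\cB^{\otimes2}}(Y,\cN\boxtimes\cN)^{tG}\in\Dqc(A\times A)$. This functor factors through the Tate category, and we have shown that $\mathbf M(\Xi_1Y)\simeq\Xi_2\mathbf M(Y)$. Since $Y_{A\times A}=Y_A\boxtimes Y_A$, Lemma~\ref{lem:trivial} gives $\mathbf M(Y_{A\times A})\simeq M\boxtimes_\Lambda M$. Apply Lemma~\ref{lem:isolated} to $\Xi_1Y_{A\times A}$. We find that
\begin{equation}\label{eq:retract}
\Xi_2(M\boxtimes_\Lambda M)\ \text{ is a retract of a finite sum of shifts of }\ M\boxtimes_\Lambda M.
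\end{equation}

The matrix of $\Xi_2$ is the identity on the graph of $\Omega\oplus\Omega$. By Lemma~\ref{lem:poly}(i), $\Xi_2$ preserves $Z_{\Omega\oplus\Omega}$ up to sign. By Proposition~\ref{prop:stab}(i), it preserves $\sigma_{\Omega\oplus\Omega}$ up to shift, and so it commutes with the functors $\gr^\phi$ up to reindexing. Apply these functors to~\eqref{eq:retract}, and use Lemma~\ref{lem:periodic} and the full faithfulness of $i_*$ on $\cP(\phi)$. Since $M\neq0$, there is an indecomposable $\sigma_\Omega$-semistable object $I$ on $A_k$ such that $\Xi_2(I\boxtimes I)$ is a summand of a finite sum of exterior products of indecomposable semistable objects.

Semistable objects have no negative self-extensions. So $\End(I'\boxtimes I'')=\End(I')\otimes_k\End(I'')$ for semistable $I'$ and $I''$, and this ring is local if they are indecomposable. By the Krull--Schmidt theorem,
$$\Xi_2(I\boxtimes I)\simeq I'\boxtimes I''\qquad\text{for some }I',I''\in\Perf(A_k).$$

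We show that this is numerically impossible. For $t\in\CC\setminus\{1\}$ let $h_t=((1-t)\Omega+t\Omega^\dagger)\oplus\Omega$. The point of the graph of $h_t$ over $(x_1,x_2)$ has components $(1-t)x_1$, $tx_1$, $x_2$, $0$ in the complexifications of $V_1$, $V_1'$, $V_2$, $V_2'$. So for the matrix of $\Xi_2$ we have
$$a+bh_t=\begin{pmatrix}1-t&0\\t&1\end{pmatrix},\qquad(c+dh_t)(a+bh_t)^{-1}=\begin{pmatrix}\Omega&0\\-\frac{t}{1-t}f&\Omega\end{pmatrix}.$$
The two parts of Lemma~\ref{lem:poly} give
$$P_I\big((1-t)\Omega+t\Omega^\dagger\big)\,Z_\Omega(I)=\pm(1-t)^g\,Z_\Omega(I')\,Z_\Omega(I'').$$
Letting $t$ tend to $1$ gives $|Z_\Omega(I)|^2=0$. But $I$ is a nonzero semistable object, a contradiction.
\end{proof}

The proposition does not pass to the special fiber formally, since a regular ring can have a singular reduction. We use the fact that it holds for every twist of the action. For $v\in1+pW$, let $\cC^v$ be the twist of $\cC$ by the standard cocycle with class $v\in H^2(G;W^\times)=W^\times/W^{\times p}$. All the $\cC^v$ have special fiber $\cC_k$. The next argument is the description of support varieties by hypersurface sections, as in Avramov--Buchweitz~\cite{ab}.

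\begin{lemma}\label{lem:twist}
If $F\in(\cC_k)^{hG}$ does not lie in $(\cC_k)_{hG}$, then for some $v\in1+pW$ the object $i_*F\in(\cC^v)^{hG}$ does not lie in $(\cC^v)_{hG}$.
\end{lemma}

\begin{proof}
Model $\cC$ by a $W$-flat dg category $\mathsf C$ with a strict action. Let $\ZZ$ act through $G$ and form the crossed product $\mathsf U=\mathsf C\rtimes\ZZ$. It is linear and flat over $S=W[y^{\pm1}]$, where $y$ is the $p$th power of the generator. Then $(\cC^v)_{hG}$ consists of the perfect $\mathsf U/(y-v)$-modules, and $(\cC^v)^{hG}$ consists of the $\mathsf U/(y-v)$-modules that are perfect over $\mathsf C$. Similarly, $F$ is a module over $\mathsf U/\mm$, where $\mm=(p,y-1)$.

Each $\xi\in\HH^2(k/S)=(\mm/\mm^2)^\vee$ gives a map $\xi_F:F\to F[2]$, which depends linearly on $\xi$. If $x\in\mm$ spans the kernel of $\xi\neq0$, then the bimodule $k\otimes_{S/x}k$ is the fiber of $\xi:k\to k[2]$. So the fiber of $\xi_F$ is $k\otimes_{S/x}F$. Consequently, if $F$ is perfect over $\mathsf U/x$, then $\xi_F$ is invertible in the Tate category of $\cC_k$.

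This applies to $x=p$, because a module over $\mathsf C_k\rtimes\ZZ$ is the cone of an endomorphism of the module induced from its restriction to $\mathsf C_k$. The endomorphisms of $F$ in the Tate category form a nonzero finite-dimensional algebra over the algebraically closed field $k$. Taking an eigenvalue, we find $\xi\neq0$ such that $\xi_F$ is not invertible. The kernel of $\xi$ is not spanned by $p$, so it is spanned by some $y-v$. Then $F$ is not perfect over $\mathsf U/(y-v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tate}]
Each $\cC^v$ is asymmetric by Remark~\ref{rem:asym}. So the case $R=k$ follows from Proposition~\ref{prop:overW} and Lemma~\ref{lem:twist}. For the other $R$, let $F\in(\cC_R)^{hG}$. Then $\REnd(F)^{tG}/\varpi\simeq\REnd(F_k)^{tG}=0$. Since $\varpi$ acts nilpotently on $\REnd(F)^{tG}$, this complex vanishes.
\end{proof}

\section{The question of Antieau and Heller}\label{sec:main}

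We can now state and prove the main result. Let $\cC_0$ be an asymmetric action, which exists by Proposition~\ref{prop:exist}. Then $\cC=\cC_0^{\otimes p}$, with the diagonal action, is again asymmetric. Put
$$\cD=\cC_{hG}\otimes_W\Perf(E).$$
Fix an isomorphism of $\CC$ with an algebraic closure of $W[1/p]$.

\begin{theorem}\label{thm:main}
The dg category $\cD_\CC$ is smooth and proper, and its Serre functor is a shift. For every $n\geq2$ divisible by $p$ and every $m\geq1$, the map
$$\pi_m(\K(\cD_\CC)/n)\longrightarrow\pi_m(\Ktop(\cD_\CC)/n)$$
is not injective.
\end{theorem}

Since $p$ is arbitrary, this answers~\cite[Question~4.2]{ah} for every $n\geq2$. By~\cite[Theorem~3.3]{ah}, it also follows that the fiber of $\Kst(\cD_\CC)\to\Ktop(\cD_\CC)$ is not bounded above, which answers the integral version of the question raised in~\cite{wei}. A finite product of our examples handles any finite set of primes at once. Our method says nothing about primes that do not divide the order of the group, so the following remains open.

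\begin{question}
Is there one smooth and proper dg category over $\CC$ such that, for infinitely many primes $n$, the map~\eqref{eq:QL} fails to be an isomorphism in arbitrarily high degrees?
\end{question}

Let $\Wb$ be the integral closure of $W$ in $\CC$. Its residue field is $k$. Write $\Kp$ for $p$-completed $K$-theory. For a $\Wb$-linear category $\cE$, reduction followed by the Dennis trace gives a natural multiplicative map~\cite{bgt}
$$\mathrm{tr}:\Kp(\cE)\longrightarrow\HH(\cE_k),$$
where Hochschild homology is taken over $k$.

\begin{lemma}\label{lem:special}
The map $\Kp(\cD_\Wb)\to\Kp(\cD_\CC)$ is an equivalence. The same holds with $\Perf(W)$ or $\Perf(E)$ in place of $\cD$.
\end{lemma}

\begin{proof}
Put $\cE=\cC\otimes\Perf(E)=\Perf(A\times E)$, so that $\cD=\cE_{hG}$. Let $R\subset\Wb$ be the ring of integers in a finite extension of $W[1/p]$. The diagonal of $E$ is built from exterior products, so Theorem~\ref{thm:tate} gives $\cD_R=(\cE_R)^{hG}$ and $\cD_k=(\cE_k)^{hG}$.

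The matrix of the generator of $G$ preserves the graph of the positive matrix $\Omega\oplus\omega$, and acts on it with determinant $\det\zeta=\pm1$. By Lemma~\ref{lem:poly}(i) and Proposition~\ref{prop:stab}(i), the generator preserves $\sigma_{\Omega\oplus\omega}$ up to a shift. The shift is zero since $G$ is finite. So $G$ preserves the hearts $\cA$ and $\cA_R$ of Lemma~\ref{lem:devissage}.

Hence $\cD_k$ and the kernel of $\cD_R\to\cD_{R[1/p]}$ have bounded $t$-structures, with noetherian hearts $\cA^{hG}$ and $\cA_R^{hG}$. The nonconnective $K$-theory of a category with such a $t$-structure is Quillen's $K$-theory of its heart~\cite{barwick,agh}. By d\'evissage~\cite{quillen}, the two hearts have the same $K$-theory. We obtain a fiber sequence
$$\K(\cD_k)\longrightarrow\K(\cD_R)\longrightarrow\K(\cD_{R[1/p]}).$$
By additivity, an extension $R\subset R'$ induces multiplication by the ramification index on $\K(\cD_k)$. So in the colimit over $R$ the fiber is rational, and it vanishes after $p$-completion. The same argument, with the standard $t$-structures, applies to $\Perf(W)$ and $\Perf(E)$.
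\end{proof}

By the lemma and Suslin's theorem~\cite{suslin}, the ring spectrum $\kappa=\Kp(\Wb)$ is $p$-complete connective complex $K$-theory, with $\pi_*\kappa=\ZZ_p[\beta]$.

\begin{lemma}\label{lem:projector}
Let $\cC_0$ be an asymmetric action. There are an equivariant endofunctor $\Pi$ of $\cC_0$, nonequivariant $W$-linear functors $\iota:\Perf(W)\to\cC_0$ and $q:\cC_0\to\Perf(W)$, and an integer $\lambda$ prime to $p$, such that
$$[\Pi]\equiv\lambda[\iota q]\pmod p\qquad\text{in }\K_0\big(\Fun_W(\cC_0,\cC_0)_\Wb\big),$$
and such that the Euler characteristic of $q\iota(W)$ is prime to $p$.
\end{lemma}

\begin{proof}
In this proof $A$, $g$, $\Omega$, $\zeta$ and $s$ refer to $\cC_0$. Choose $e$ with $p^e>2g+1$. For $j\in\ZZ$, the element $\epsilon=\omega+j\theta$ has $\epsilon+\bar\epsilon=1$ and $\epsilon\bar\epsilon=p+Dj(j+1)$. By Hensel's lemma we can choose $j$ so that $p^e$ divides $\epsilon\bar\epsilon$. Let $L$ be the pullback of the Poincar\'e bundle along $(1,\epsilon\Omega)$, which has class $h_0=\epsilon\Omega+\bar\epsilon\Omega^\dagger$. Since $\zeta^\dagger\Omega\zeta=\Omega$, we have $\zeta^*L\cong L$, and a rigidification at the origin makes $L$ an object of $\cB^{hG}$. Under $\cC_0'\otimes\cC_0\simeq\Fun_W(\cC_0,\cC_0)$, let $\Pi$ correspond to the equivariant object $s(L\boxtimes L)$. The object $L\boxtimes L$ of $\cC_0'\otimes\cC_0$ corresponds to a composite $\iota q$ with $\iota(W)=L$.

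Let $h=h_0\oplus h_0$. The point of the graph of $h_0$ over $x$ has components $\epsilon x$ in $V$ and $\bar\epsilon x$ in $V'$. So for the matrix of $s$,
$$\nu=a+bh=\begin{pmatrix}\bar\epsilon&\epsilon\\\epsilon&\bar\epsilon\end{pmatrix},\qquad c+dh=\begin{pmatrix}\bar\epsilon\Omega^\dagger&\epsilon\Omega\\\epsilon\Omega&\bar\epsilon\Omega^\dagger\end{pmatrix}\equiv h\nu\pmod{\epsilon\bar\epsilon}.$$
The determinant $(\bar\epsilon-\epsilon)^g$ of $\nu$ is prime to $p$, because $(\bar\epsilon-\epsilon)^2=1-4\epsilon\bar\epsilon$. The group $\Pic^0$ is divisible over $\Wb$. So Lemma~\ref{lem:FM}(iii) gives
$$\nu^*[s(L\boxtimes L)]=\lambda\,\nu^*[L\boxtimes L]\cdot[L']^{p^e}\qquad\text{in }\K_0(A^2_\Wb)$$
for some line bundle $L'$, where $\lambda=\pm\det\nu$. Now $L'$ is defined on a projective $W$-scheme of dimension $2g+1$, so $([L']-1)^{p^e}=0$ and $[L']^{p^e}\equiv1\pmod p$. Also $\nu_*\nu^*$ is multiplication by a class of rank prime to $p$, so $\nu^*$ is injective on $\K_0/p$. This proves the congruence.

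Finally, $\chi(\Pi,\id)=\chi(L\boxtimes L,\cO_0)=1$ by Remark~\ref{rem:asym}. Hence $\chi(\iota q,\id)$ is prime to $p$. If $q=\RHom(L'',-)$, then $\chi(\iota q,\id)=\chi(L,L'')$. By Serre duality this is $\pm\chi(q\iota(W))$.
\end{proof}

\begin{lemma}\label{lem:fixed}
Let $G$ act trivially on $\kappa$ and on $k$. There are equivariant maps $\kappa\to\Kp(\cC_\Wb)$ and $\HH(\cC_k)\to k$, the first of them $\kappa$-linear, such that the composite
$$\kappa\longrightarrow\Kp(\cC_\Wb)\xrightarrow{\ \mathrm{tr}\ }\HH(\cC_k)\longrightarrow k$$
is nonzero on $\pi_0$.
\end{lemma}

\begin{proof}
Take $\Pi$, $\iota$ and $q$ from Lemma~\ref{lem:projector}, and put
$$Y=\lim\big(\cdots\xrightarrow{\Pi}\Kp(\cC_{0,\Wb})\xrightarrow{\Pi}\Kp(\cC_{0,\Wb})\big),\qquad H=\HH(\cC_{0,k})[\Pi^{-1}].$$
Both carry $G$-actions. On the homotopy groups of $\Kp(\cC_{0,\Wb})\otimes_\kappa\FF_p$ and of $\HH(\cC_{0,k})$, the functor $\Pi$ acts as $\lambda\iota q$. This is a unit multiple of a projector onto the image of $\iota$, which is $\FF_p$, respectively $k$, in degree zero. So $H\simeq k$, necessarily with the trivial action. As $\FF_p=\kappa/(p,\beta)$ is a finite $\kappa$-module, we also see that $q:Y\to\kappa$ becomes an equivalence after tensoring with $\FF_p$. Both sides are $p$-complete and bounded below, so it is an equivalence of $\kappa$-modules. The trace commutes with $q$. Hence the equivariant map $Y\to\Kp(\cC_{0,\Wb})\to\HH(\cC_{0,k})\to H$ is nonzero on $\pi_0$.

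Taking $p$-fold products gives equivariant maps
$$Y^{\otimes_\kappa p}\longrightarrow\Kp(\cC_\Wb)\longrightarrow\HH(\cC_k)\simeq\HH(\cC_{0,k})^{\otimes p}\longrightarrow k$$
whose composite is nonzero on $\pi_0$. The group $G$ acts on $\pi_0Y\cong\ZZ_p$ by a character, so it acts trivially on $\pi_*(Y^{\otimes_\kappa p})\cong\ZZ_p[\beta]$. Since $H^*(G;\ZZ_p)$ is concentrated in even degrees, the homotopy fixed point spectral sequence degenerates. So a generator of $\pi_0(Y^{\otimes_\kappa p})$ lifts to a homotopy fixed point, which gives the required map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In characteristic zero, the crossed product of a smooth and proper category by a finite group is smooth and proper. The Serre functor of $\cC_{0,\CC}$ is equivariantly isomorphic to a shift twisted by a character of $G$. The $p$th power of this character is trivial. So the Serre functor of $\cC_\CC$ is equivariantly a shift, and hence that of $\cD_\CC$ is a shift.

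Let $p^e$ be the largest power of $p$ dividing $n$. We construct classes $x_m\in\pi_m\Kp(\cD_\Wb)$, for $m\geq1$, such that
\begin{equation}\label{eq:classes}
\mathrm{tr}(x_m)\neq0\qquad\text{and}\qquad\beta^jx_m\text{ is divisible by $p^e$ for some $j$.}
\end{equation}

Let $m$ be odd. The reduced integral homology of $G$ is concentrated in odd degrees, so the Atiyah--Hirzebruch spectral sequence for $\kappa_*(BG)$ degenerates. Choose $y_m\in\kappa_m(BG)$ with nonzero image in $H_m(G;\FF_p)$. The odd periodic $K$-homology of $BG$ is $(\QQ_p/\ZZ_p)^{p-1}$, which is divisible. So some $\beta^jy_m$ is divisible by $p^e$. Take homotopy orbits in Lemma~\ref{lem:fixed} and compose with the assembly map:
$$\kappa\otimes BG_+\longrightarrow\Kp(\cC_\Wb)_{hG}\longrightarrow\Kp\big((\cC_\Wb)_{hG}\big).$$
Let $y'_m$ be the image of $y_m$. By Lemma~\ref{lem:fixed}, the image of $y_m$ in $\pi_m(\HH(\cC_k)_{hG})$ maps to a nonzero element of $H_m(G;k)$. The assembly map $\HH(\cC_k)_{hG}\to\HH((\cC_k)_{hG})$ is split injective: it is the inclusion of the summand of the identity in the decomposition of the Hochschild complex of a crossed product by conjugacy classes~\cite{lorenz}. Hence $\mathrm{tr}(y'_m)\neq0$.

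To reach the even degrees, we find $\eta\in\pi_1\Kp(E_\Wb)$ with nonzero trace. By Lemma~\ref{lem:special}, this group is $\pi_1\Kp(E_\CC)$, so it surjects onto $\Pic(E_\Wb)[p]$ and then onto $\Pic(E_k)[p]\cong\ZZ/p$. Choose $\eta$ with nonzero image. Since $\K_1(k;\ZZ/p)=0$, localization shows that $\K_1(E_k;\ZZ/p)$ injects into $k(E)^\times/p$. On this group the trace is $d\log$, which is injective. So $\mathrm{tr}(\eta)\neq0$. The exterior products $x_m=y_m'\times1$ and $x_{m+1}=y_m'\times\eta$ satisfy~\eqref{eq:classes}, by the K\"unneth formula for Hochschild homology.

By Lemma~\ref{lem:special} we may view each $x_m$ in $\pi_m\Kp(\cD_\CC)$. It is not divisible by $p$, because its trace is a nonzero element of a $k$-vector space. So its image in $\pi_m(\K(\cD_\CC)/p^e)$ is nonzero, and by~\eqref{eq:classes} this image is killed by a power of $\beta$. By~\cite[Theorem~3.3]{ah}, $\Ktop(\cD_\CC)/p^e\simeq(\K(\cD_\CC)/p^e)[\beta^{-1}]$, so the class dies in topological $K$-theory. The comparison map modulo $p^e$ is a direct summand of the comparison map modulo $n$, and the theorem follows.
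\end{proof}

\begin{thebibliography}{LMPSZ25}

\bibitem[AP06]{ap} D.~Abramovich and A.~Polishchuk, \emph{Sheaves of $t$-structures and valuative criteria for stable complexes}, J. Reine Angew. Math. \textbf{590} (2006), 89--130.

\bibitem[AGH19]{agh} B.~Antieau, D.~Gepner, and J.~Heller, \emph{$K$-theoretic obstructions to bounded $t$-structures}, Invent. Math. \textbf{216} (2019), 241--300.

\bibitem[AH18]{ah} B.~Antieau and J.~Heller, \emph{Some remarks on topological $K$-theory of dg categories}, Proc. Amer. Math. Soc. \textbf{146} (2018), 4211--4219; arXiv:1709.01587.

\bibitem[AB00]{ab} L.~L. Avramov and R.-O. Buchweitz, \emph{Support varieties and cohomology over complete intersections}, Invent. Math. \textbf{142} (2000), 285--318.

\bibitem[Bar15]{barwick} C.~Barwick, \emph{On exact $\infty$-categories and the Theorem of the Heart}, Compos. Math. \textbf{151} (2015), 2160--2186.

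\bibitem[Bay19]{bayer} A.~Bayer, \emph{A short proof of the deformation property of Bridgeland stability conditions}, Math. Ann. \textbf{375} (2019), 1597--1613.

\bibitem[BMS16]{bms} A.~Bayer, E.~Macr\`i, and P.~Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. \textbf{206} (2016), 869--933.

\bibitem[BBD82]{bbd} A.~A. Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982), 5--171.

\bibitem[Bla16]{blanc} A.~Blanc, \emph{Topological K-theory of complex noncommutative spaces}, Compos. Math. \textbf{152} (2016), 489--555.

\bibitem[BGT14]{bgt} A.~J. Blumberg, D.~Gepner, and G.~Tabuada, \emph{Uniqueness of the multiplicative cyclotomic trace}, Adv. Math. \textbf{260} (2014), 191--232.

\bibitem[Bri07]{bridgeland} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. (2) \textbf{166} (2007), 317--345.

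\bibitem[FLZ22]{flz} L.~Fu, C.~Li, and X.~Zhao, \emph{Stability manifolds of varieties with finite Albanese morphisms}, Trans. Amer. Math. Soc. \textbf{375} (2022), 5669--5690.

\bibitem[Huy06]{huybrechts} D.~Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

\bibitem[LMPSZ25]{lmpsz} C.~Li, E.~Macr\`i, A.~Perry, P.~Stellari, and X.~Zhao, \emph{Stability conditions on products of curves and Hilbert schemes of surfaces}, arXiv:2512.14207.

\bibitem[Liu21]{liu} Y.~Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. \textbf{770} (2021), 135--157; arXiv:1907.09326.

\bibitem[Lor92]{lorenz} M.~Lorenz, \emph{On the homology of graded algebras}, Comm. Algebra \textbf{20} (1992), 489--507.

\bibitem[Muk81]{mukai} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981), 153--175.

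\bibitem[NSV87]{nsv} K.~S. Narain, M.~H. Sarmadi, and C.~Vafa, \emph{Asymmetric orbifolds}, Nuclear Phys. B \textbf{288} (1987), 551--577.

\bibitem[Orl02]{orlov} D.~O. Orlov, \emph{Derived categories of coherent sheaves on abelian varieties and equivalences between them}, Izv. Math. \textbf{66} (2002), 569--594.

\bibitem[Pol96]{polishchuk} A.~Polishchuk, \emph{Symplectic biextensions and a generalization of the Fourier--Mukai transform}, Math. Res. Lett. \textbf{3} (1996), 813--828.

\bibitem[Qui73]{quillen} D.~Quillen, \emph{Higher algebraic $K$-theory. I}, Lecture Notes in Math., vol.~341, Springer, 1973, pp.~85--147.

\bibitem[Sus84]{suslin} A.~A. Suslin, \emph{On the $K$-theory of local fields}, J. Pure Appl. Algebra \textbf{34} (1984), 301--318.

\bibitem[Tre19]{treumann} D.~Treumann, \emph{Smith theory and geometric Hecke algebras}, Math. Ann. \textbf{375} (2019), 595--628.

\bibitem[Wei26]{wei} C.~Wei, \emph{Algebraic and semi-topological Quillen--Lichtenbaum comparisons for singular schemes}, arXiv:2604.27373 (revised version).

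\end{thebibliography}
\end{document}
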